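\documentclass[a4paper,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumitem,hyperref}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[subsection]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{remark}
\newtheorem{rmk}[thm]{Remark}
\numberwithin{equation}{section}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\F}{\mathbb F}
\newcommand{\cO}{\mathcal O}
\newcommand{\cM}{\mathcal M}
\newcommand{\cA}{\mathcal A}
\newcommand{\cH}{\mathcal H}
\newcommand{\cY}{\mathcal Y}
\newcommand{\fm}{\mathfrak m}
\newcommand{\bv}{\mathbf v}
\newcommand{\be}{\mathbf e}
\newcommand{\bc}{\mathbf c}
\newcommand{\bg}{\mathbf g}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\pr}{pr}
\DeclareMathOperator{\cg}{cong}
\DeclareMathOperator{\GL}{GL}

\title[Optimal congruences in large slope]{Optimal congruences between two-dimensional crystalline representations of large slope}
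\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
We study the largest disc around $a=0$ on which the crystalline representation $V_{k,a}$ is constant modulo a given power of $p$. For $p\geq5$ and $p+1\nmid k-1$, we compute its exact radius modulo all large powers of $p$. Outside a sparse set of weights, we compute it modulo every power. For the reduction modulo $p$, we find the exact radius for all weights and all primes, $p=2$ included. These results sharpen a theorem of Bergdall and Levin.
\end{abstract}
\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}
Fix a prime $p$, and let $v$ be the valuation on $\overline\Q_p$ with $v(p)=1$. For $k\geq2$ and $v(a)>0$, let $V_{k,a}$ be the irreducible crystalline representation of $G_{\Q_p}$ with Hodge--Tate weights $0,k-1$ and Frobenius polynomial $X^2-aX+p^{k-1}$. Write $\overline V_{k,a}$ for its semisimplified reduction. The representation $V_{k,0}$ is induced from a character, and $V_{k,a}$ approaches it as $a\to0$. This article measures how fast.

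\subsection{Main result}
Put
\[
\cg(a,a')=\inf_{g\in G_{\Q_p}}v\bigl(\tr(g\mid V_{k,a})-\tr(g\mid V_{k,a'})\bigr).
\]
When the reductions are irreducible, this is the exact depth to which stable lattices in the two representations are congruent (\cite[Th\'eor\`eme 1]{Car}). For real $n\geq0$, let $\delta_p(k,n)$ be the least $s\geq 0$ such that $\cg(a,0)>n$ whenever $v(a)>s$. Thus $\delta_p(k)=\delta_p(k,0)$ is the slope beyond which $\overline V_{k,a}\cong\overline V_{k,0}$.

Berger, Li, and Zhu proved $\delta_p(k)\leq\lfloor\frac{k-2}{p-1}\rfloor$ (\cite{BLZ}). Bergdall and Levin lowered this to $\lfloor\frac{k-1}{p}\rfloor$ (\cite[Theorem 1.1.1]{BL}) and recorded the expectation, which goes back to Gouv\^ea (\cite{Gou}), that $\lfloor\frac{k-1}{p+1}\rfloor$ suffices. Arsovski obtained $\lfloor\frac{k-1}{p+1}\rfloor+\lfloor\log_p(k-1)\rfloor$ for $p\geq5$ and $p+1\nmid k-1$ (\cite{Ars}). For $p\geq11$, the ghost theorem of Liu, Truong, Xiao, and Zhao determines the slopes at which a very generic reducible reduction occurs, and they obey the expected bound (\cite{LTXZ}; see \cite{Wan} for non-generic cases). Torti gave sufficient conditions for congruences modulo powers of $p$ (\cite{Tor}), extending a theorem of Berger (\cite{Ber12}).

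We are after exact values. Write
\[
h=k-1=(p+1)m+r\quad(0\leq r\leq p),\qquad c=m-v\tbinom hm,\qquad \kappa=(h-m)\tbinom hm.
\]
With $j$ running over the integers $m<j\leq h/p$, set
\begin{align*}
\delta&=\max\Bigl\{c,\ \max_j\Bigl(\tfrac12\bigl(h-1-(p-1)j\bigr)-v\tbinom h{pj}\Bigr)\Bigr\},\\
\tau_0&=\max\Bigl\{c,\ \max_j\Bigl(h-m-1-(p-1)j-v\tbinom h{pj}\Bigr)\Bigr\}.
\end{align*}
Comparing term by term gives $c\leq\tau_0\leq\delta\leq m$. For a positive integer $h'$ and $m'=\lfloor h'/(p+1)\rfloor$, let
\[
W(h')=(p+1)^2\,h'\tbinom{h'-1}{m'}^2p^{h'-2m'-2}.
\]
If $p\geq5$ and $r\neq0$, define
\begin{equation}\label{eq:s}
s_\epsilon(h)=\sum_{\substack{N\geq0\\ N\equiv\epsilon\bmod2}}\ \sum_{h_1,\dots,h_N}\ \prod_{i=1}^N\frac{W(h_i)}{h_{i-1}+h_i}\qquad(\epsilon=0,1),
\end{equation}
where $h_0=h$ and the $h_i$ are positive integers with $p+1\mid h_{i-1}+h_i$. These series converge rapidly in $\Q_p$, by \eqref{eq:chain} below. Finally, put
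\[
\tau=m-v(\kappa)-\min\{v(s_0(h)),v(s_1(h))\}.
\]

\begin{thm}\label{thm:A}
Suppose $p\geq5$ and $p+1\nmid k-1$. Then $-\infty<\tau\leq\tau_0$. If $v(a),v(a')>\delta$, then $\cg(a,a')\geq v(a-a')-\tau_0$. If $v(a),v(a')>\delta+\tau_0-\tau$, then
\[
\cg(a,a')=v(a-a')-\tau.
\]
For every $n\geq0$ outside the open interval $(\delta-\tau_0,\ \delta+\tau_0-2\tau)$,
\[
\delta_p(k,n)=\max\{\delta,\ n+\tau\}.
\]
\end{thm}

The excluded interval is usually empty. The hypothesis of the next statement fails for a proportion less than $3p^{2-p}$ of the weights.

\begin{cor}\label{cor:A}
Suppose in addition that $v(m+D)<(p-2)\max\{1,D-1\}$ for all $D\geq1$. Then
\[
\tau=\tau_0=m-v(\kappa)+\max\{0,\ v(m+1)+r+1-p\},
\]
and $\delta_p(k,n)=\max\{\delta,n+\tau\}$ for all $n\geq0$.
\end{cor}

Our second theorem has no hypothesis on $p$ or $k$.

\begin{thm}\label{thm:B}
For every prime $p$ and every $k\geq2$, we have $\delta_p(k)=\delta$. If $v(a),v(a')>\delta$, then $\cg(a,a')\geq v(a-a')-\delta$. If $\delta=c$, this is an equality, and $\delta_p(k,n)=n+c$ for all $n\geq0$.
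\end{thm}

So $\delta_p(k,n)\leq n+\lfloor\frac{k-1}{p+1}\rfloor$ always, with equality when $p\nmid\binom hm$. For $p\geq5$ we find $\delta_p(2p+1,n)=\max\{\frac12,n\}$, which for $n=0$ agrees with \cite[Th\'eor\`eme 3.2.1]{Ber10}. Another example is $\delta_5(29,n)=\max\{\frac72,n+3\}$. The leading terms of \eqref{eq:s} can cancel, and $\tau<\tau_0$ does occur (Remark \ref{rmk:cancel}).

Two cases are not settled here. Inside the interval excluded in Theorem \ref{thm:A}, we only place $\delta_p(k,n)$ between $\max\{\delta,n+\tau\}$ and $n+\tau_0$. If $n>0$, $\delta>c$, and either $p\leq3$ or $r=0$, we only place it between $\delta$ and $n+\delta$.

\subsection{Method}
Following \cite{BL}, we write down the Frobenius on Kisin's $\varphi$-module and change basis until it is integral. Bergdall and Levin do this over a disc. We work over an annulus and ask only for an integral \'etale $\varphi$-module. In a suitable basis, the Frobenius is built from two expansions of an incomplete beta integral, and all of the difficulty comes from the denominators created by integrating (Section \ref{sec:family}). In Section \ref{sec:descent} we remove them by a Birkhoff factorization, which yields a family of representations over $v(a)>\delta$.

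Section \ref{sec:modp} shows that this disc is maximal. If $\delta=c$, the family is non-constant to first order modulo $p$. If $\delta>c$, the middle factor of the Birkhoff factorization has a pole on $v(a)=\delta$, and this pole is visible in the periods.

The number $\tau$ measures the tangent vector to the family at $a=0$. In Section \ref{sec:higher} we let the weight vary $p$-adically. The tangent vector acquires poles at certain negative integers $-h'$, whose residues are multiples of the tangent vectors in the weights $h'$. Solving the resulting recursion gives \eqref{eq:s}. Recovering a function from residues of this kind is a familiar device, for instance in Zamolodchikov's recursion for conformal blocks.

\section{Kisin modules and families}

\subsection{Background}
Let $F$ be a finite extension of $\Q_p$ containing $\varpi=p^{1/2}$, which we enlarge freely. For an interval $I\subset(0,\infty)$, let $\cO_I$ be the ring of Laurent series over $F$ that converge for $v(u)\in I$. Put $v_\sigma(\sum f_nu^n)=\inf(v(f_n)+n\sigma)$. The valuation of a matrix is the least valuation of an entry. Let $\varphi(u)=u^p$, so that $v_\sigma(\varphi f)=v_{p\sigma}(f)$. Let $G_\infty\subset G_{\Q_p}$ be the stabilizer of a compatible system of $p$-power roots of $-p$.

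The filtered module $D^*_{\rm cris}(V_{k,a})$ has a basis $e_0,\varphi e_0$, where $e_0$ spans $\mathrm{Fil}^h$ and $\varphi^2e_0=a\varphi e_0-p^he_0$. Kisin attaches to it a $\varphi$-module $\cM$ over the open unit disc, with the following properties (\cite[\S1.2, 1.3.8, 1.3.13, 2.1.4, 2.1.5]{Kis06}).
\begin{enumerate}[label=(K\arabic*)]
\item Over $v(u)>1/p$, a basis of $\cM$ is $(1+u/p)^{-h}e_0,\ \varphi e_0$. The map $\varphi^*\cM\to\cM$ is an isomorphism away from $u=-p$.
\item $\cM$ descends to a Kisin module $\mathfrak M$. Under Fontaine's contravariant equivalence (\cite{Fon}), the \'etale $\varphi$-module of $\mathfrak M$ corresponds to a lattice in $V_{k,a}|_{G_\infty}$. The space $V_{k,a}$ is identified with the $\varphi$-equivariant linear maps $\mathfrak M\to A_{\inf}\otimes F$, and evaluating these on $D^*_{\rm cris}$ gives the crystalline periods.
\end{enumerate}

\begin{lemma}\label{lem:annulus}
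Let $0<\sigma<1$. Let $e$ be a basis of $\cM\otimes\cO_{[\sigma,p\sigma]}$ with $\varphi(e)=eC$ on $v(u)=\sigma$. If $C^{\pm1}$ have integral coefficients and converge on $(0,\sigma]$, then $C$ defines the \'etale $\varphi$-module of a lattice in $V_{k,a}|_{G_\infty}$.
\end{lemma}
\begin{proof}
By (K1), the rule $e=\varphi(e)C^{-1}$ extends $e$ to a basis over $(0,p\sigma]$. So $C$ and $\mathfrak M$ define \'etale $\varphi$-modules over the bounded Robba ring that become isomorphic over the Robba ring. This base change is fully faithful (\cite[Theorem 6.3.3]{Ked05}).
\end{proof}

\subsection{Discs of constant reduction}
Rozensztajn used Kisin's deformation rings to study the locus with a given reduction (\cite{Roz}). We need a variant that allows any residual representation.

\begin{prop}\label{prop:cover}
Let $s>0$ be rational, and suppose $\overline V_{k,a}$ is constant on the closed disc $\mathbb D=\{v(a)\geq s\}$. Then there are a smooth surjection of affinoids $\cY\to\mathbb D$ and a continuous representation $G_{\Q_p}\to\GL_2(\cO(\cY))$ whose fibers above $a$ are isomorphic to $V_{k,a}$. There is also a column $f\in(B^+_{\max}\widehat\otimes\cO(\cY))^2$ that specializes at each point to the periods of a generator of $\mathrm{Fil}^h$. A function on $\cY$ whose values depend only on $a$ is analytic on $\mathbb D$.
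\end{prop}
\begin{proof}
Let $R^\square$ be the framed crystalline deformation ring of $\overline V_{k,0}$, with weights $0,h$ and determinant $\det V_{k,0}$. Let $\mathcal X$ be its rigid generic fiber. By \cite[2.5.5, 2.6.1, 2.7.2, 2.7.7]{Kis08}, the modules $D^*_{\rm cris}$, their filtrations, and their period maps are interpolated by projective modules over $R^\square[1/p]$. In particular, $b=a/p^s$ lies in $R^\square[1/p]$. Each deformation of $D^*_{\rm cris}(V_{k,a})$ with fixed determinant comes from a unique deformation of $a$, so the map $b$ is smooth above $\mathbb D$. Its image contains $\mathbb D$, because after extending scalars each $V_{k,a}$ has a lattice with semisimple reduction.

We claim that an affinoid of $\mathcal X$ already covers $\mathbb D$. Each irreducible component of $\operatorname{Spec}R^\square$ on which $b$ is non-constant is finite over a ring $\cO_F[\![X_1,\dots,X_d]\!]$. Let $Q=\sum_\alpha Q_\alpha(T)X^\alpha$ be the product of the minimal polynomials of $b$ over these rings. The $Q_\alpha$ have bounded degrees and coefficients, so there is an $N$ such that those with $0<|\alpha|\leq N$ generate the same $\cO_F$-module as those with $\alpha\neq0$. For $|T|\leq1$, the series $Q(X,T)$ is non-zero and vanishes somewhere in the open polydisc. Hence
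\[
|Q_0(T)|<\max_{0<|\alpha|\leq N}|Q_\alpha(T)|.
\]
By the maximum principle, the ratio of the two sides is at most $\epsilon^N$ for a fixed $\epsilon<1$ in $p^{\Q}$. So $Q(X,T)$ is not a unit on the closed polydisc of radius $\epsilon$, and it has a zero there. The preimages of this polydisc are affinoid, which proves the claim.

Let $\cY$ be the part of such an affinoid lying over $\mathbb D$, replaced by a finite cover by affinoid opens on which $\mathrm{Fil}^h$ is free. Since $\cY\times_{\mathbb D}\cY$ is reduced, the last assertion is faithfully flat descent (\cite[Theorem 3.1]{BG}).
\end{proof}

\begin{cor}\label{cor:traces}
Let $s\geq 0$ be rational. If $\overline V_{k,a}$ is constant on $v(a)>s$, then each $\tr(g\mid V_{k,a})$ is a power series in $a/p^s$ with integral coefficients. If $s>0$ and it is constant on $v(a)\geq s$, then no non-constant coefficient is a unit.
\end{cor}
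\begin{proof}
The traces are analytic, integral, and residually constant on each closed disc of constancy.
\end{proof}

\section{An explicit family of $\varphi$-modules}\label{sec:family}

\subsection{The Frobenius}
Put $x=u/p$, so that $\varphi(x)=p^{p-1}x^p$, and let
\[
G=(1+x)^h,\qquad H=(1+1/x)^h,\qquad G_-=\sum_{i\leq m}\tbinom hix^i,\qquad G_+=G-G_-.
\]
Write $E_{ij}$ for the matrix units, $U(f)=1+fE_{12}$, and $L(f)=1+fE_{21}$. Let $\lambda\in\{0,\frac12,1\}$ be a parameter, to be chosen later. By (K1),
\[
e=\bigl(p^\lambda u^mG^{-1}e_0,\ \ \varphi e_0-aG_-G^{-1}e_0\bigr)
\]
is a basis of $\cM$ over $1/p<v(u)<\infty$. Set
\[
I_+=\frac{aG_+}{p^\lambda u^mG},\qquad I_-=\frac{aG_-}{p^\lambda u^mH},\qquad \Pi=u^{pm}\begin{pmatrix}0&-p^{-\lambda}u^r\\p^\lambda&0\end{pmatrix}.
\]
Then $e\diag(G,1)U(-I_+)=(p^\lambda u^me_0,\varphi e_0-ae_0)$ and $e\diag(H,1)U(I_-)=(p^\lambda u^mx^{-h}e_0,\varphi e_0)$. Therefore
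\begin{equation}\label{eq:frob}
\varphi\bigl(e\diag(G,1)U(-I_+)\bigr)=e\diag(H,1)U(I_-)\,\Pi.
\end{equation}
The derivative of $G_+/G$ with respect to $x$ is $\kappa x^m(1+x)^{-h-1}$. Integrating from $0$ and from $\infty$ gives
\begin{equation}\label{eq:I}
\begin{aligned}
I_+&=\frac{a\kappa}{p^{m+\lambda}}\sum_{j>m}\binom{-h-1}{j-m-1}\frac{x^{j-m}}j&&(v(x)>0),\\
I_-&=\frac{a\kappa}{p^{m+\lambda}}\sum_{n\geq h-m}\binom{-h-1}{n-h+m}\frac{x^{h-m-n}}n&&(v(x)<0).
\end{aligned}
\end{equation}

\subsection{Small denominators}
We will pair the term $j$ of $I_+$ with the term $n=pj$ of $I_-$. Let $\nu=v(h-m)$. It equals $1+v(m)$ if $r=0$, equals $1+v(m+1)$ if $r=p$, and vanishes otherwise. For $j>m$ we always write $D=j-m$, and we put
\begin{gather*}
B_j^+=\tbinom{h+D-1}h,\qquad B_j^-=\tbinom{h+pD-r}h,\\
d(j)=c-\nu+v(j)-\tfrac12\bigl((p-1)D-r-1\bigr),\qquad d^\pm(j)=d(j)-v(B^\pm_j).
\end{gather*}

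\begin{lemma}\label{lem:compare}
We have $\delta=\max\{c,\max_jd^-(j)\}\geq0$ and
\[
\tau_0=\max\bigl\{c,\ \max_j\bigl(d^-(j)-\tfrac12((p-1)D-r+1)\bigr)\bigr\}.
\]
\end{lemma}
\begin{proof}
For $n\geq h-m$, let $\beta_n=\binom hn$ and $\beta_n'=\frac\kappa n\binom{-h-1}{n-h+m}$. Then $\sum\beta_nx^{-n}=H\sum\beta'_nx^{-n}$. So for $\eta>0$ the minima of $v(\beta_n)+\eta n$ and $v(\beta'_n)+\eta n$ agree. If $n>h-m$ is prime to $p$, then $v(\beta_n)\geq v(\beta_{n-1})$ and $v(\beta_n')\geq v(\beta'_{h-m})$. So each minimum occurs at $n=h-m$ or at some $n=pj$ with $j>m$.

Now note that $d^-(j)=\frac12(h-1-(p-1)j)-v(\beta'_{pj})$, and take $\eta=\frac{p-1}{2p}$ for $\delta$ and $\eta=\frac{p-1}p$ for $\tau_0$. The index $n=h-m$ contributes $c-\frac{p-r}{2p}$ and $c-\frac{p-r}p$ respectively, and both are at most $c$. The index $n=h$ shows that $\delta>-\frac12$, and $\delta\in\frac12\Z$.
\end{proof}

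Since $d(j)\in\frac12\Z$, we have
\begin{equation}\label{eq:star}
d(j)>c\ \Longrightarrow\ (p-1)D\leq2(v(j)-\nu)+r\leq2v(j)+p-1.
\end{equation}
Reversing the order of the numerators gives
\[
\frac{B^-_j}{B^+_j}=\prod_{l=D}^{pD-r}\frac{h+l}l=\prod_{l=D}^{pD-r}\frac{(p+1)j-l}l,
\]
and so
\begin{equation}\label{eq:regular}
pD-r<p^{v(j)}\ \Longrightarrow\ d^+(j)=d^-(j).
\end{equation}
Call $j$ \emph{dominant} if, for one of the two signs, $d^\pm(j)>c$ and $d^\pm(j)\geq d^\pm(j')$ whenever $m<j'<j$.

\begin{lemma}\label{lem:dominant}
Let $j$ be dominant and $\epsilon=v(j)$. Then $d^-(j)\leq d^+(j)$, and $j$ is of one of the following types.
\begin{enumerate}[label=(\roman*)]
\item $0<pD-r<p^\epsilon$. Here $\epsilon\geq1$, $D\leq p^{\epsilon-1}$, and $d^+(j)=d^-(j)$.
\item $r=p-1$, $D=1$, $\epsilon=0$. Here $d^+(j)=c+\frac12=d^-(j)+v(h+1)$.
\item $p=r=D=2$ and $4\mid m$. Here $d^+(j)=c+\frac12$ and $d^-(j)<c$.
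\item $r=p-1$ and $(p,\epsilon,D)$ is $(3,1,2)$ or $(2,2,3)$. Here $d^+(j)=d^-(m+1)$.
\end{enumerate}
\end{lemma}
\begin{proof}
Let $D=1$. Then \eqref{eq:star} excludes $r=p$ and $(\epsilon,r)=(1,0)$, and it forces $r=p-1$ if $\epsilon=0$. So $j$ has type (i) or (ii).

Now let $p^i<D\leq p^{i+1}$. If $r=0$ and $D=p^{i+1}$, then \eqref{eq:star} gives $\epsilon>\nu\geq1+\min\{\epsilon,i+1\}$. So $\epsilon>i+2$, and $j$ has type (i). Otherwise $p^{i+1}\leq pD-r<p^{i+2}$. For $j'=j-p^i$, the ratios
\[
\frac{B^+_j}{B^+_{j'}}=\binom{h+D-1}{p^i}\Big/\binom{D-1}{p^i},\qquad
\frac{B^-_j}{B^-_{j'}}=\binom{h+pD-r}{p^{i+1}}\Big/\binom{pD-r}{p^{i+1}}
\]
are $p$-integral by Lucas's theorem. So dominance forces $(p-1)p^i\leq2(\epsilon-v(j'))$, whence $\epsilon>i=v(j')$. If $\epsilon\geq i+2$, then $j$ has type (i). If $\epsilon=i+1$, then $(p-1)p^i\leq2$, which leaves three cases.

\emph{$p=3$ and $\epsilon=1$.} By \eqref{eq:star}, $D=r=2$. Then $3\mid h$ and $d^+(j)=d(j)=c+\frac12=d^-(m+1)$.

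\emph{$p=2$, $\epsilon=2$, and $D=3$.} Here $m\equiv1\bmod8$, and \eqref{eq:star} forces $r=1$. Then $4\mid h$ and $d^+(j)=d(j)=c+\frac32=d^-(m+1)$.

\emph{$p=2$ and $D=2^\epsilon\in\{2,4\}$.} Here $2D\mid m$, and \eqref{eq:star} excludes $r=0$. If $r=1$, then $d(j)=c+1$ and both $B_j^\pm$ are even, so $j$ is not dominant. If $r=2$, then $d(j)=c+\frac12$ and $h\equiv2\bmod4$. So $B_j^-$ is even, and $B_j^+$ is odd only for $D=2$.
\end{proof}

If $\delta>c$, let $J=\{j:d^-(j)=\delta\}$, let $j_1=m+D_1$ be its least element, and put $\epsilon_1=v(j_1)$. Let $J'$ be $J$ together with the index of type (iv), if there is one with $d^+(j)=\delta$. If $\delta=c$, put $J=\emptyset$.

\begin{cor}\label{cor:dominant}
\begin{enumerate}[label=(\alph*)]
\item We have $d^+(j)\leq\delta$, unless $\delta=c$ and $j$ has type {\rm(ii)} or {\rm(iii)}.
\item Suppose $\delta>c$. Then $d^+=\delta$ on $J$, and $J'\subset p^{\epsilon_1}\Z$. Either $\max J'=\max J$ or $J=\{m+1\}$. The index $j_1$ has type {\rm(i)}, or else it has type {\rm(ii)} and $p\nmid m(m+1)$.
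\end{enumerate}
\end{cor}
\begin{proof}
If $\max d^+>\delta$, each index attaining the maximum is dominant, so it has type (ii) or (iii). The maximum is then $c+\frac12$, and (a) follows.

In (b), the elements of $J$ are dominant. An index $j$ of type (i) is the first multiple of $p^{v(j)}$ after $m$, so $j>j_1$ implies $v(j)>\epsilon_1$. If $J'$ contains an index $j$ of type (iv), then $j_1=m+1$, $v(j)=\epsilon_1+1$, and no dominant index lies between $j_1$ and $j$. Finally, in type (ii) we have $h+1\equiv m\bmod p$.
\end{proof}

\section{Descent}\label{sec:descent}

\subsection{Two factorization lemmas}
Let $R=\Z_p[\varpi][\![b]\!]$, with maximal ideal $\fm$, and put $a=p^\delta b$. The valuation of an element of $R$ is the least valuation of a coefficient. Let $\cA$, $\cA_0$, $\cA_\infty$ be the $\fm$-adic completions of $R[x^{\pm1}]$, $R(\!(x)\!)$, $R(\!(1/x)\!)$.

Write $U_n=x^nE_{12}$ and $L_n=x^nE_{21}$. For $n\geq1$, call the monomials $U_n$, $L_{n-1}$, $x^nE_{ii}$ \emph{positive}, and call $U_{1-n}$, $L_{-n}$, $x^{-n}E_{ii}$ \emph{negative}. Every matrix is uniquely $X_++X_0+X_-$, where $X_+$ involves only positive monomials, $X_-$ only negative ones, and $X_0$ is constant and diagonal. Products of positive matrices are positive, and likewise for negative ones.

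\begin{lemma}\label{lem:birkhoff}
Each $X\in1+bM_2(\cA)$ factors uniquely as $\Gamma_+\Delta\Gamma_-$ in $1+bM_2(\cA)$, with $\Gamma_+-1$ positive, $\Gamma_--1$ negative, and $\Delta$ constant and diagonal. If $\det X=1$, the factors have determinant $1$. If $X$ lies, modulo $\varpi^i$, in a closed subalgebra spanned by monomials, then so do the factors.
\end{lemma}
\begin{proof}
Solve for the coefficients of $b,b^2,\dots$ in turn. Each step only multiplies earlier coefficients and splits the result into its three parts. The claim on determinants follows from the uniqueness of the analogous scalar factorization.
\end{proof}

Put $\omega=r-2\lambda$ and $\Phi(X)=\Pi\varphi(X)\Pi^{-1}$. Then
\begin{equation}\label{eq:Phi}
\Phi(U_n)=-p^{(p-1)n-\omega}L_{pn-r},\qquad\Phi(L_n)=-p^{(p-1)n+\omega}U_{pn+r}.
\end{equation}
On diagonal matrices, $\Phi$ applies $\varphi$ and swaps the entries.

\begin{lemma}\label{lem:hensel}
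Suppose $0\leq\omega\leq p-1$. Let $A\in M_2(\cA_\infty)$ and $B\in M_2(\cA_0)$ be congruent to $\diag(H,1)$ and $\diag(G,1)$ modulo $\fm$. Then there is a unique $P\in1+\fm M_2(\cA)$ such that, with
\[
Y=P^{-1}B,\qquad N=P^{-1}A\,\Phi(Y)^{-1},
\]
the matrix $Y-1$ is positive and $N_+=0$. The same holds over each quotient of $R$. It also holds for $p=\omega=2$ and $h$ even, if $\cA,\cA_0,\cA_\infty$ are replaced by their subrings in which odd powers of $x$ have coefficients in $2R$.
\end{lemma}
\begin{proof}
By \eqref{eq:Phi}, $\Phi$ sends positive matrices into $M_2(\cA)$. Modulo $\varpi$, it kills every positive monomial except $L_0$ when $\omega=0$ and $U_1$ when $\omega=p-1$. In the variant with $p=\omega=2$, the survivors are $2U_1$ and $U_2$.

We must solve $Y_-+Y_0=1$ and $(P^{-1}A\Phi(1+Y_+)^{-1})_+=0$. Modulo $\fm$, a solution is $P=1$. Adding $X\in\fm^iM_2(\cA)$ to $P^{-1}$ changes the left-hand sides, modulo $\fm^{i+1}$, by
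\[
(XB)_-+(XB)_0\qquad\text{and}\qquad(XA)_+-\bigl(A\,\Phi((XB)_+)\bigr)_+.
\]
It suffices to show that this linear map is bijective on $\fm^iM_2(\cA)/\fm^{i+1}M_2(\cA)$. Without the $\Phi$-term, it preserves each entry and is unitriangular on the positive and non-positive parts separately, because $G\in1+x\Z[x]$ and $H\in1+x^{-1}\Z[x^{-1}]$. The $\Phi$-term only carries one off-diagonal entry to the other, in one direction. So the map is block triangular and bijective.
\end{proof}

\subsection{Removing the denominators}\label{ss:swap}
Call the weight \emph{exceptional} if $\delta=c$, $p=r=2$, and $4\mid m$. Choose
\[
\lambda=\begin{cases}1&\text{if $\delta=c$, $r=p$, and the weight is not exceptional,}\\ \frac12&\text{if $\delta>c$ and $r\neq0$,}\\0&\text{otherwise.}\end{cases}
\]
Then $0\leq\omega\leq p-1$, except that $\omega=2$ in exceptional weights. The factor $a\kappa/p^{m+\lambda}$ in \eqref{eq:I} has valuation $\mu=\delta-c+\nu-\lambda\geq0$. We note that
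\begin{equation}\label{eq:mu2}
\text{if $p=2$ and $\delta>c$, then $\mu\geq1$ unless $r=1$ and $m$ is even.}
\end{equation}
Indeed, $\nu\geq1$ if $r\neq1$, and $d^-(m+1)\geq c+\frac32$ if $r=1$ and $m$ is odd.

Let
\[
\Sigma^+=\{j>m:v(j)>\mu\}\cup J,\qquad\Sigma^-=\{j>m:v(pj)>\mu\}.
\]
For $j\in J$, the inequality $\delta\leq d(j)$ gives $\mu\leq v(j)+\frac12$, so $J\subset\Sigma^-$. Write $I_\pm=I'_\pm+I''_\pm$, where $I''_+$ collects the terms $j\in\Sigma^+$ and $I''_-$ collects the terms $n=pj$ with $j\in\Sigma^-$. Then $I'_+\in xR[\![x]\!]$ and $I'_-\in R[\![1/x]\!]$.

Put $\xi=x/p^{(p-1)/2}$, $\widehat U_n=p^{(\omega+1)/2}\xi^nE_{12}$, and $\widehat L_n=p^{-(\omega+1)/2}\xi^nE_{21}$. By \eqref{eq:I} and \eqref{eq:Phi},
\[
U(I''_+)=1+b\sum_{j\in\Sigma^+}q^+_j\widehat U_D,\qquad U(I''_-)=\Phi\Bigl(1-b\sum_{j\in\Sigma^-}q^-_j\widehat L_{-D}\Bigr),
\]
where $v(q_j^\pm)=\delta-d^\pm(j)$. Indices of type (ii) or (iii) have $v(j)\leq\mu$, so they lie in $\Sigma^+$ only if they lie in $J$. By Corollary \ref{cor:dominant}, all the $q^\pm_j$ are therefore integral. If $\delta>c$, then $q_j^-$ is a unit exactly for $j\in J$, and the set of $j$ for which $q_j^+$ is a unit lies between $J$ and $J'$.

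The matrices $\widehat U_n,\widehat L_n,\xi^nE_{ii}$ multiply like $U_n,L_n,x^nE_{ii}$. So Lemma \ref{lem:birkhoff} gives
\begin{equation}\label{eq:swap}
\Bigl(1-b\sum q_j^-\widehat L_{-D}\Bigr)\Bigl(1+b\sum q_j^+\widehat U_D\Bigr)=\Gamma_+\Delta\Gamma_-,\qquad\Delta=\diag(\vartheta,\vartheta^{-1}),
\end{equation}
with $\vartheta\in R^\times$. Define
\[
A=\diag(H,1)U(I_-')\Phi(\Gamma_+\Delta),\qquad B=\diag(G,1)U(-I'_+)\Gamma_-^{-1}.
\]
On the circle $v(u)=\sigma_0:=\frac{p+1}{2p}$, equation \eqref{eq:frob} becomes
\begin{equation}\label{eq:frob2}
\varphi(eB)=eA\,\Pi.
\end{equation}

We record three facts about \eqref{eq:swap}. Put $\omega_n=|(p-1)n+\omega|$, and let $g_n\in\frac12\Z_{\geq0}\cup\{\infty\}$ be the valuation of the coefficient of $\widehat L_n$ in $\Gamma_\pm$.

\emph{Grading.} For each $i$, the $\widehat L_n$ and $\widehat U_{-n}$ with $p^i\mid m-n$, together with the diagonal monomials $\xi^n$ with $p^i\mid n$, span a subalgebra. It contains the terms of \eqref{eq:swap} with $p^i\mid j$. So Lemma \ref{lem:birkhoff} bounds the valuations of all other coefficients of $\Gamma_\pm$ below by $\min\{v(q_j^\pm):p^i\nmid j\}$. In an exceptional weight $\mu=1$, so only even $j$, and hence only even $n$, occur.

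\emph{Scaling.} Write $\Phi(\Gamma_+)$ and the adjugate $\Gamma_-^{-1}$ in terms of $x$. Up to sign, the coefficients of $\widehat L_n$, $\widehat U_{-n}$, and $\xi^n$ are multiplied by
\begin{equation}\label{eq:scale}
p^{(\omega_n-1)/2},\qquad p^{(\omega_n+1)/2},\qquad p^{(p-1)|n|/2},
\end{equation}
respectively. The monomial $\widehat L_n$ turns into $U_{pn+r}$ if $n\geq0$, and into $L_n$ if $n<0$.

\emph{Rationality.} After conjugation by $\diag(p^\lambda,1)$, the left side of \eqref{eq:swap} has coefficients in $\Q_p[a]$, even in $a$ on the diagonal and odd off it. The factors inherit this property, so
\begin{equation}\label{eq:rational}
g_n':=g_n+\tfrac12(\omega_n-1)\in(\delta+\lambda+\Z)\cup\{\infty\}.
\end{equation}

\begin{lemma}\label{lem:integral}
We have $g'_n\geq0$ for all $n$. If $\delta>c$, then $g'_n>0$ except possibly in these cases:
\begin{enumerate}[label=(\arabic*)]
\item $n=-1$, $D_1=1$, and either $r=p-1$ or $(p,r)=(2,0)$;
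\item $n=-2$, $D_1=2$, $p=r=2$, and $4\mid h$;
\item $n=0$, $D_1=1$, $(p,r)=(3,2)$, and $3\mid h$;
\item $n=1$, $D_1=1$, $(p,r)=(2,1)$, and $4\mid h$.
\end{enumerate}
\end{lemma}
\begin{proof}
If $\delta=c$, then a finite $g_n'$ is an integer and is at least $-\frac12$. So suppose $\delta>c$ and $g_n'\leq0$. Then $\omega_n\leq1$.

We claim $g_n=0$. This is clear if $\omega_n=1$. If $\omega_n=0$, then $g_n\leq\frac12$. Since $\delta=d^-(j_1)$, \eqref{eq:rational} gives $g_n\equiv\frac12(p-1)(D_1+n)\bmod\Z$. When $p=2$, the index $j_1$ is even. So $g_n$ is an integer unless $p=2$ and $m-n$ is odd. In that case $n=-\omega$, so \eqref{eq:mu2} gives $\mu\geq1$. Then $\Sigma^\pm\subset2\Z$, and the grading gives $g_n=\infty$, a contradiction.

By the claim and the grading, $p^{\epsilon_1}\mid m-n$. If $j_1$ has type (ii), then $p$ is odd and $\omega=p-2$. So $n=-1$, or $p=3$ and $n=0$; in the latter case $m\equiv1\bmod3$. These are cases (1) and (3).

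If $j_1$ has type (i), then $n\leq-D_1$ or $n\geq p^{\epsilon_1}-D_1\geq1$. The second option forces $p=2$, $\omega=0$, and $n=D_1=\epsilon_1=1$. Then $r=1$ and $m\equiv1\bmod4$, which is case (4). In the first option, $D_1=1$ implies $r\neq p$, so $\omega\leq p-2$, and we obtain case (1). If $D_1\geq2$, then $p=r=D_1=-n=2$ and $\epsilon_1\geq2$, which is case (2). In all four cases $\omega_n=1$, so $g_n'=0$.
\end{proof}

\subsection{The integral family}
By Lemma \ref{lem:integral} and \eqref{eq:scale}, Lemma \ref{lem:hensel} applies to $A$ and $B$. In an exceptional weight we use its variant. This is allowed because $h$ is even, $\Gamma_\pm$ involve only even powers of $x$, and the odd powers in $I'_\pm$ have odd denominators while $\mu=1$. Let $P,Y,N$ be the resulting matrices.

It is convenient to adjoin roots of $u$. Put
\[
\rho=\frac r{p+1},\qquad\theta=\frac h{p^2-1},\qquad\Theta=\diag(p^\lambda u^{m+\theta},u^{p\theta}),\qquad w=\begin{pmatrix}0&-1\\1&0\end{pmatrix},
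\]
and write $X^\Theta=\Theta X\Theta^{-1}$. Then $\Theta\Pi\varphi(\Theta)^{-1}=w$, and $N_+=0$ means that
\begin{equation}\label{eq:N}
N^\Theta\in\begin{pmatrix}R[\![p/u]\!]&p^\lambda u^{-\rho}R[\![p/u]\!]\\p^{1-\lambda}u^{\rho-1}R[\![p/u]\!]&R[\![p/u]\!]\end{pmatrix}.
\end{equation}
Conjugating $N\Pi$ by $\diag(p^\lambda,1)$ thus gives an \'etale $\varphi$-module with coefficients in $R$. We call $N^\Theta w$ its \emph{normalized matrix}. Let $\mathbf V$ be the corresponding representation of $G_\infty$ over $R$.

\begin{thm}\label{thm:family}
For $v(b)>0$, the specialization of $\mathbf V$ at $b$ is a lattice in $V_{k,p^\delta b}|_{G_\infty}$. Consequently $\overline V_{k,a}\cong\overline V_{k,0}$ whenever $v(a)>\delta$.
\end{thm}
\begin{proof}
Specialize $b$. Since $P=BY^{-1}$, the series $P^{\pm1}$ converge on $1<v(u)\leq p\sigma_0$. Since $P=A\Phi(Y)^{-1}N^{-1}$, they converge on $\sigma_0\leq v(u)<1$. So $eP$ is a basis over $[\sigma_0,p\sigma_0]$, and \eqref{eq:frob2} gives $\varphi(eP)=ePN\Pi$. Now apply Lemma \ref{lem:annulus}. Semisimple representations modulo $p$ are tame, so they are determined by their restrictions to $G_\infty$ (as in \cite[Corollary 2.3.2]{BL}).
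\end{proof}

Call an exponent $q\in\frac1{p+1}\Z$ \emph{primitive} if $q<0$ and $p\nmid(p+1)q$.

\begin{lemma}\label{lem:nontrivial}
Let $r\neq0$. Consider an \'etale $\varphi$-module with coefficients in $\cO_F[\varepsilon]/(\varepsilon^2)$ whose normalized matrix reduces to $(1+\varepsilon f)w$ modulo $\fm_F$. If the off-diagonal part of $f$ is non-zero and has only primitive exponents, then the trace of some $g\in G_\infty$ has a unit as its $\varepsilon$-coefficient.
\end{lemma}
\begin{proof}
Since $r\neq0$, the residual representation is absolutely irreducible. If the conclusion failed, the deformation would be trivial modulo $\fm_F$ by \cite[Th\'eor\`eme 1]{Car}. So $f=X-w\varphi(X)w^{-1}$ for a Laurent series $X$ in $u^{1/(p+1)}$. The least off-diagonal exponent on the right, if negative, is $p$ times an exponent of $X$, and so is not primitive.
\end{proof}

\section{The radius modulo $p$}\label{sec:modp}

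\subsection{The case $\delta=c$}
\begin{prop}\label{prop:linear}
If $\delta=c$, the coefficient of $b$ in $\tr(g\mid\mathbf V)$ is a unit for some $g\in G_\infty$.
\end{prop}
\begin{proof}
Work modulo $(\varpi,b^2)$. Then $A=\diag(H,1)U(I_-')$ and $B=\diag(G,1)U(-I_+')L(\ell)$, where $\ell E_{21}=b\sum q_j^-\widehat L_{-D}$. Hence
\begin{align*}
Y_{12}&=-GI'_+-P_{12},&N_{12}&=HI'_--P_{12}-H\Phi(Y)_{12},\\
Y_{21}&=\ell-GP_{21},&N_{21}&=-HP_{21}-\Phi(Y)_{21}.
\end{align*}
In particular, $P_{12}$ involves only positive powers of $x$. If $\omega<p-1$, then $\Phi(Y)_{21}=0$, so $P_{21}$ involves only negative powers.

Suppose $\lambda=1$, so that $r=p$ and $\omega=p-2$. Here $m+1\in\Sigma^-$ and $d^-(m+1)=c$, so $\ell$ is a unit multiple of $b/x$. Then $P_{21}=\ell$ and $N_{21}=-H\ell$. By \eqref{eq:N}, the off-diagonal part of $N^\Theta$ is a unit multiple of $bu^{\rho-1}E_{21}$, and Lemma \ref{lem:nontrivial} applies.

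Suppose $\lambda=0$. We claim $\Phi(Y)_{12}=0$. This is clear if $r>0$. If $r=0$, then \eqref{eq:scale} shows that $\ell=0$ unless $p=2$ and $d^-(m+1)=c$. But for $p=2$,
\[
d^-(m+1)-c=v(m+1)-1-v(m)-v\tbinom{3m+2}2,
\]
which is positive if $m\equiv3\bmod4$ and negative otherwise. So $\ell=0$, whence $P_{21}=Y_{21}=0$, and the claim follows.

Thus the constant term of $N_{12}$ is that of $I_-'$, namely $ap^{-m}\binom hm$. So the off-diagonal part of $N^\Theta$ is a unit multiple of $bu^{-\rho}E_{12}$. If $0<r<p$, apply Lemma \ref{lem:nontrivial}. In an exceptional weight $u^{-\rho}=\varphi(u^{\rho-1})$, so a change of basis replaces $u^{-\rho}E_{12}$ by $-u^{\rho-1}E_{21}$, and the lemma applies again. If $r=0$, then $N^\Theta w$ is a constant matrix whose trace is a unit multiple of $b$. The representation is then a fixed twist of an unramified one, and we take $g$ to be a lift of Frobenius.
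\end{proof}

\subsection{The case $\delta>c$}
Assume $\delta>c$ in the next three statements.

\begin{lemma}\label{lem:modvarpi}
Modulo $\varpi$, we have $N_0=\diag(\vartheta^{-1},\vartheta)$ and $P=U(\alpha)L(\ell)$, where $\alpha$ is a monomial and $\ell\in\F_p[\![b]\!]\,x^{-D_1}$.
\end{lemma}
\begin{proof}
Work modulo $\varpi$. By Lemma \ref{lem:integral},
\[
A=\diag(H,1)U(I'_-+\alpha)\diag(\vartheta^{-1},\vartheta),\qquad B=\diag(G,1)U(-I'_+)L(\ell).
\]
Here $\ell$ is a multiple of $x^{-D_1}$, and is zero outside cases (1) and (2). The term $\alpha$ is a multiple of $x^2$ in case (3), a multiple of $x^3$ in case (4), and zero otherwise. By uniqueness, it suffices to check that $P=U(\alpha)L(\ell)$ solves the problem in Lemma \ref{lem:hensel}. With $z=-GI'_+-\alpha$, this choice gives
\[
Y=\begin{pmatrix}G+z\ell&z\\\ell(1-G)-z\ell^2&1-z\ell\end{pmatrix}.
\]
If $\ell\neq0$, then $x^{D_1}\mid G-1$ and $x^{2D_1}\mid z$. Indeed $j_1\in\Sigma^+$, and in case (2) the terms of $I'_+$ with odd $j$ vanish by \eqref{eq:mu2}. So $Y-1$ is positive.

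We next compute $\Phi(Y)$. If $\omega=p-1$, then $r=p$ and $\mu>v(m+1)$, so $Y$ has no $U_1$-term. If $r=1$ and $\ell\neq0$, then $p=2$ and $m$ is odd. So $x^2\mid G-1$ and, by \eqref{eq:mu2}, $x^3\mid z$. Then $Y$ has no $L_0$-term. Hence $\Phi(Y)=1$ if $r\neq0$, and $\Phi(Y)$ is a constant upper unipotent matrix if $r=0$. Finally,
\[
N=L(-\ell)\begin{pmatrix}H&HI'_-+\alpha(H-1)\\0&1\end{pmatrix}\diag(\vartheta^{-1},\vartheta)\,\Phi(Y)^{-1}.
\]
The divisibility of $h$ in cases (3) and (4) shows that $\alpha(H-1)$ has no positive powers of $x$. So $N_+=0$, and $N_0$ is as stated.
\end{proof}

\begin{lemma}\label{lem:pole}
The image of $\vartheta$ in $\F_p[\![b]\!]$ is not a polynomial.
\end{lemma}
\begin{proof}
Put $q^\pm=\sum q^\pm_j\xi^{\pm D}\bmod\varpi$. After a diagonal conjugation, \eqref{eq:swap} reduces to $L(-bq^-)U(bq^+)=\Gamma_+\Delta\Gamma_-$. Let $(f',f)$ be the second row of $\Gamma_+^{-1}$, so $f(0)=1$. Comparing second rows gives $f'-bq^-f=-b(q^-f)_{<0}$, and then
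\[
(1-b^2\mathcal K)f=\vartheta^{-1},\qquad\text{where }\mathcal Kf=\bigl(q^+(q^-f)_{<0}\bigr)_{\geq0}.
\]
The subscripts refer to powers of $\xi$. So $\vartheta$ is the constant term of $(1-b^2\mathcal K)^{-1}1$.

If $J=\{m+1\}$, this is $(1-b^2q_{m+1}^+q_{m+1}^-)^{-1}$. Otherwise, by Corollary \ref{cor:dominant}, $q^+$ and $q^-$ have the same largest index $D$. On the polynomials of degree less than $D$, the operator $\mathcal K$ is then a composite of two triangular isomorphisms. By Cramer's rule, $\vartheta$ is a non-zero polynomial of degree at most $2D-2$ divided by one of degree $2D$.
\end{proof}

\begin{prop}\label{prop:pole}
The reduction $\overline V_{k,a}$ is not constant on $v(a)\geq\delta$.
\end{prop}
\begin{proof}
We express $\vartheta$ in terms of periods, using generalized power series as in \cite{Ked01}. Let $\breve\Z_p$ be the Witt vectors of $\overline\F_p$. Let $\cH_\sigma$ be the Banach ring of series $\sum_{q\in\Q}z_qu^q$ over $\breve\Z_p\otimes F$ with $v_\sigma>-\infty$ for which each set $\{q:v(z_q)+q\sigma<C\}$ is bounded and well ordered. Here $\varphi$ also acts on $\breve\Z_p$. An embedding $\mathbb C_p^\flat\subset\overline\F_p(\!(u^\Q)\!)$ induces $\varphi$-equivariant maps $A_{\inf}\to\cH_\sigma$ for $\sigma>0$, and $B^+_{\max}\to\cH_\sigma$ for $\sigma\geq1$. In this proof, a subscript $q$ denotes the coefficient of $u^q$.

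Choose a basis of $V_{k,a}$. Let $f$ be the column of periods of $e_0$, and $Z$ the matrix of periods of $e\Theta^{-1}$. The first column of $Z$ is $\zeta=u^{-\theta}f/G$, and $\det Z=u^{-(p+1)\theta}\det(f,\varphi f)/G$. Both formulas may be read in $\cH_{3/2}$. We will show that
\begin{equation}\label{eq:Omega}
\Omega:=\frac{\det(\zeta_0,\varphi\zeta_0)}{(\det Z)_0}\equiv\vartheta(b)\bmod p^\eta\qquad\text{for }v(b)>0,
\end{equation}
where $\eta=\min\{\frac16,\frac1{p+1}\}$. Note that $\Omega$ depends neither on the basis nor on $e_0$.

By \eqref{eq:N}, $N^\Theta w=K+N'$, where $K\in\GL_2(\cO_F)$, and $N'$ has negative exponents and $v_{1/p}(N')\geq\eta$. By Lemma \ref{lem:modvarpi}, the lower left entry of $K$ is $\vartheta(b)$ modulo $\varpi$. The rows $z$ of $Z'=ZP^\Theta$ satisfy $\varphi(z)=z(K+N')$. They lie in $\cH_\sigma$ for $\sigma\in[\sigma_0,p\sigma_0]$, and by this equation also for $\sigma\in[1/p,1]$. Moreover $v_{1/p}(z)=v_1(z)$. Scale $z$ so that this number is $0$. Then
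\[
v\bigl(\varphi(z_{q/p})-z_qK\bigr)+q/p\geq\eta\qquad\text{for all }q.
\]
If $q>0$ and $v(z_q)+q/p<\eta$, then all the $z_{q/p^i}$ have the same valuation, which contradicts well ordering. If $q<0$ and $v(z_q)+q<\eta$, then all the $z_{p^iq}$ have the same valuation, which contradicts $v_1(z)=0$. So
\begin{equation}\label{eq:hahn}
v(z_q)+q\geq\eta+\max\{0,q(1-1/p)\}\quad(q\neq0),\qquad\varphi(z_0)\equiv z_0K\bmod p^\eta.
\end{equation}
In particular, $v_1(z)=v(z_0)$ defines a norm on $V_{k,a}$ with values in $v(F)$. Take the basis to be orthonormal for it. Modulo $\fm_F$, the rows of $Z'_0$ are then independent solutions of $\varphi(z)=zK$, so $Z_0'\in\GL_2(\breve\Z_p\otimes\cO_F)$.

By Lemma \ref{lem:modvarpi}, the first column of $(P^\Theta)^{-1}$ is $(1,-p^{-\lambda}u^\rho\ell)$, up to an error with $v_1\geq\eta$. The monomial $p^{-\lambda}u^\rho\ell$ has exponent $\rho-D_1$. By \eqref{eq:hahn}, its contribution to $\zeta_0$ has valuation at least $\eta+\frac12(1-\rho)+\rho-\lambda\geq\eta$. So, modulo $p^\eta$, the vector $\zeta_0$ is the first column of $Z_0'$, and $(\det Z)_0=\det Z_0'$. Since $\varphi(Z_0')\equiv Z_0'K$, we obtain \eqref{eq:Omega}.

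Now suppose the reduction is constant on $v(b)\geq0$, and take $\cY$ and $f$ from Proposition \ref{prop:cover}. At each point, $\det(f,\varphi f)$ is a non-zero scalar times $t^h$, where $t$ is the cyclotomic period. So $(\det Z)_0$ is a unit of $\cO(\cY)$ times a fixed element of $\breve\Z_p[1/p]$, which is non-zero by the previous paragraph. Hence $\Omega\in\breve\Z_p\widehat\otimes\cO(\cY)$. Apply a $\Z_p$-linear retraction $\breve\Z_p\to\Z_p$. The resulting function depends only on $b$, so it is a power series in $b$ whose coefficients tend to $0$. By \eqref{eq:Omega}, its coefficients agree with those of $\vartheta$ modulo $p^\eta$. This contradicts Lemma \ref{lem:pole}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:B}]
By Theorem \ref{thm:family} and Corollary \ref{cor:traces}, all traces are integral power series in $b$. So $\cg(a,a')\geq v(b-b')=v(a-a')-\delta$. If $\delta=c$, Proposition \ref{prop:linear} gives equality. It remains to see that the reduction is not constant on $v(a)\geq\delta$ when $\delta>0$. This follows from Proposition \ref{prop:linear} and Corollary \ref{cor:traces} if $\delta=c$, and from Proposition \ref{prop:pole} if $\delta>c$.
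\end{proof}

\section{The radius modulo powers of $p$}\label{sec:higher}
From now on, $p\geq5$ and $r\neq0$. We first bound all Taylor coefficients of the traces, and then compute the size of the linear ones.

\subsection{A uniform congruence}
\begin{prop}\label{prop:uniform}
Let $\gamma=\delta-\tau_0$. Modulo $p^\gamma$, the traces of $\mathbf V$ are independent of $b$.
\end{prop}
\begin{proof}
We may assume $\gamma>0$, so that $\delta>c$, $\lambda=\frac12$, and $\omega=r-1$. It suffices to arrange that
\begin{equation}\label{eq:goal}
N^\Theta\equiv\diag(H\vartheta^{-1},\vartheta)\bmod p^\gamma,
\end{equation}
because the change of basis $\diag(1,\vartheta)$ then removes $\vartheta$. If $\gamma=\frac12$, this follows from Lemma \ref{lem:modvarpi} and \eqref{eq:N}.

If $\gamma\geq1$, repeat Section \ref{ss:swap} with $\Sigma^\pm$ the set of all $j>m$. The $q_j^\pm$ are integral by Corollary \ref{cor:dominant}. Now $I'_+=0$, and $I'_-$ has valuation at least $\mu\geq\gamma-\frac12$. If $d(j)\leq c$, then $v(q_j^\pm)\geq\gamma$. If $d(j)>c$, we claim
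\begin{equation}\label{eq:dagger}
D\leq1+\tfrac12v(j),\qquad v(q_j^\pm)\geq\gamma-\tfrac12\bigl((p-1)D-\omega\bigr).
\end{equation}
The first inequality follows from \eqref{eq:star}. If $v(j)\geq1$, then \eqref{eq:star} also gives $pD-r\leq D+2v(j)<p^{v(j)}$, and the second inequality follows from \eqref{eq:regular} and Lemma \ref{lem:compare}. If $v(j)=0$, then $D=1$, $r=p-1$, and $d(j)=c+\frac12$, so it holds again.

Consider the coefficient in $\Gamma_\pm$ of $\widehat L_n$ or $\widehat U_{-n}$. By the grading, its valuation is at least $v(q_j^\pm)$ for some sign and some $j$ with $p^{v(j)}\mid m-n$. If $d(j)>c$, then $n\equiv-D\bmod p^{v(j)}$ and \eqref{eq:dagger} force $|n|\geq D$, unless $n=0$, $D=1$, and $\omega=p-2$. Either way $\omega_n\geq(p-1)D-\omega$. For a diagonal monomial $\xi^n$ with $n\neq0$, the same argument gives $p^{v(j)}\mid n$, so $|n|\geq D$. By \eqref{eq:scale}, the off-diagonal entries of $A$ and $B$ therefore vanish modulo $p^{\gamma-1/2}$. Since $2\gamma-1\geq\gamma$, their diagonal parts are $\diag(H\vartheta^{-1},\vartheta)$ and $\diag(G,1)$ modulo $p^\gamma$.

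So Lemma \ref{lem:hensel} and the proof of Theorem \ref{thm:family} apply, and they give a family with the same traces as $\mathbf V$. By uniqueness, $P$, $Y$, and $N$ are diagonal modulo $p^{\gamma-1/2}$. Their diagonal parts then solve the diagonal problem modulo $p^\gamma$, whose unique solution has $N=\diag(H\vartheta^{-1},\vartheta)$. With \eqref{eq:N}, this proves \eqref{eq:goal}.
\end{proof}

\subsection{The tangent vector}
We let the weight vary. Give $\Q_p\langle y\rangle$ its Gauss valuation, and put
\[
G=(1+x)^y,\qquad H=(1+1/x)^y,\qquad\Psi=\prod_{i\geq1}\varphi^i(G)^{(-1)^i}.
\]
Since $v(l!)\leq(l-1)/4$ for $l\geq 1$, the series $H$ and $\Psi$ converge for $\frac14<\sigma<\frac34$, with $v_\sigma(H-1)\geq1-\sigma$ and $v_\sigma(\Psi-1)\geq p\sigma-1$.

Consider pairs $(f_1,f_2)$ of Laurent series over $\Q_p\langle y\rangle$, with exponents in $-\rho+\Z$ and $\rho+\Z$ respectively. They stand for the off-diagonal entries of a matrix. Define
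\[
\partial(X_1,X_2)=\bigl(H^{-1}X_1+\varphi X_2,\ HX_2+\varphi X_1\bigr).
\]

\begin{lemma}\label{lem:pr}
Let $\frac14<\sigma\leq\sigma'<\frac34$. A pair $f$ converging on $[\sigma,\sigma']$ is uniquely $\partial X+\pr f$, where $X$ converges on $[\sigma,p\sigma']$ and $\pr f$ has only primitive exponents. Moreover $v_0(\pr f)\geq v_\sigma(f)$. If $f$ has only negative exponents, so does $X$.
\end{lemma}
\begin{proof}
The exponent $0$ does not occur, as $r\neq0$. The negative exponents of one component that are not primitive are exactly $p$ times the negative exponents of the other. Split $X=X_{>0}+X_{<0}$ by the sign of the exponents, and let $f'$ have primitive exponents. Then the map sending $(X,f')$ to $X_{>0}+\varphi X_{<0}+f'$, with the components of $\varphi X_{<0}$ swapped, is an isometric isomorphism for the supremum norms. The map $(X,f')\mapsto\partial X+f'$ differs from it by an operator of norm less than $1$, and both preserve negative exponents. The inequality is the case $\sigma'=\sigma$.
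\end{proof}

By uniqueness, $\pr f$ does not depend on the interval. Put $h_D=(p+1)D-r$, and define
\begin{align*}
\mathbf a_r&=(p+1)\pr\Bigl(\Psi\sum_{l\geq0,\ p\nmid l+r}\binom{-y-1}l\frac{p^lu^{-\rho-l}}{py+r+(p+1)l},\ 0\Bigr),\\
\bc_{r,D}&=(p+1)\pr\Bigl(\Psi\binom{-y-1}{pD-r}\frac{p^{pD-r-1}}{u^{p(D-\rho)}},\ -\Psi^{-1}\binom{-y-1}{D-1}\frac{u^{p(D-\rho)}}{p^D}\Bigr),\\
\bv(h)&=\mathbf a_r(h)+\sum_{D\geq1}\frac{\bc_{r,D}(h)}{h+h_D}.
\end{align*}
We measure these vectors by $v_0$. Comparing with \eqref{eq:I} shows that, at $y=h$,
\begin{equation}\label{eq:v}
\frac{\kappa}{p^m}\bv(h)=\pr\bigl(\Psi Q_-/H,\ -\Psi^{-1}\varphi(Q_+/G)\bigr),\qquad Q_\pm=u^{-h/(p+1)}G_\pm.
\end{equation}

\begin{lemma}\label{lem:tangent}
The least valuation of $\frac d{da}\tr(g\mid V_{k,a})|_{a=0}$, for $g\in G_\infty$, is $v(\kappa)-m+v_0(\bv(h))$.
\end{lemma}
\begin{proof}
At $b=0$, the solution in Lemma \ref{lem:hensel} is
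\[
Y=\diag\Bigl(\prod_{i\geq0}\varphi^{2i}G,\ \prod_{i\geq0}\varphi^{2i+1}G\Bigr),\qquad P=\Phi(Y)^{-1},\qquad N=\diag(H,1).
\]
Replacing $b$ by $-b$ conjugates everything by $\diag(1,-1)$. So, modulo $a^2$, we have $P^\Theta=P|_{b=0}(1+aX)$ and $N^\Theta=\diag(H,1)(1+af)$, with $X$ and $f$ off-diagonal. By \eqref{eq:frob}, $f+\partial X$ is the pair to which $\pr$ is applied in \eqref{eq:v}. Since $\frac14<\sigma_0<\frac34$, we get $\pr f=\kappa p^{-m}\bv(h)$.

The exponents of $f$ are negative, so $f-\pr f=\partial X'$ with $X'$ having bounded coefficients. After inverting $p$, the first order deformation of the \'etale $\varphi$-module is therefore given by $\pr f$. Rescale the parameter so that $v_0(\pr f)=0$, and apply Lemma \ref{lem:nontrivial}.
\end{proof}

Let $r'=p+1-r$ and $\iota(f_1,f_2)=(-f_2,-f_1)$. The involution $\iota$ intertwines $\partial$ and $\pr$ for $(r',-y)$ with $\partial$ and $\pr$ for $(r,y)$.

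\begin{lemma}\label{lem:residue}
We have $\bc_{r,D}(-h_D)=W(h_D)\,\iota\bv(h_D)$.
\end{lemma}
\begin{proof}
Since $\varphi(\Psi)=\Psi^{-1}/\varphi(G)$, we have $\partial(\Psi Q,0)=(\Psi Q/H,\Psi^{-1}\varphi(Q/G))$. Add this to the pair in \eqref{eq:v} with $Q=Q_+$, or with $Q=-Q_-$. Writing $q=ph/(p+1)$, we find
\[
\kappa p^{-m}\bv(h)=p^{-h}\pr(\Psi u^q,0)=-\pr(0,\Psi^{-1}u^{-q}).
\]
Use this in the weight $h'=h_D$, for which $m'=D-1$, $\kappa'=h'\binom{h'-1}{m'}$, and $q=p(D-\rho)$. Applying $\iota$ gives, at $y=-h'$,
\[
\pr(\Psi u^{-q},0)=\kappa'p^{-m'}\iota\bv(h'),\qquad-\pr(0,\Psi^{-1}u^q)=\kappa'p^{h'-m'}\iota\bv(h').
\]
At this point both binomial coefficients in $\bc_{r,D}$ equal $\binom{h'-1}{m'}$. The two powers of $p$ combine to $(1+p)p^{h'-2m'-2}$, as required.
\end{proof}

Put $\nabla_Df=(f(y)-f(-h_D))/(y+h_D)$. This operator does not decrease Gauss valuations. Let $\bg_r=\mathbf a_r+\sum_D\nabla_D\bc_{r,D}$.

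\begin{lemma}\label{lem:g}
The valuation of $\bc_{r,D}$ grows at least linearly in $D$. Moreover,
\begin{align*}
\bg_r&\equiv(u^{-\rho}/r,\ 0)\bmod p&&(2\leq r\leq p-2),\\
\bg_{p-1}&\equiv(-u^{-\rho},\ u^{\rho-1})\bmod p,\\
\bg_p&\equiv(0,\ u^{\rho-1}-u^{\rho-2})\bmod p,\\
\bg_1&\equiv\bigl((1+p-py)u^{-\rho}-\tfrac p2(y+1)u^{-\rho-1},\ 0\bigr)\bmod p^2.
\end{align*}
\end{lemma}
\begin{proof}
All values of $v_0$ are integers, and we apply Lemma \ref{lem:pr} with $\sigma$ tending to $\frac14$ or $\frac34$.

Consider a binomial coefficient of degree $l$ in $y$ times $p^lu^q$, with $q>-l-1$, possibly multiplied by $\Psi$. Its projection has valuation greater than $l-v(l!)-\frac{l+1}4$, hence at least $\max\{l/2,\min\{l,3\}\}$. Next, for $l=0,1$, the projection of $(\Psi-1)u^{-\rho-l}$ has valuation greater than $\frac54$. Finally, the second component in $\bc_{r,D}$ contributes valuation at least $\frac34p(D-\rho)-D-\frac{D-1}4$. This exceeds $1$ if $D\geq2$ or $r=1$, and is positive if $r<p$.

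These bounds give the growth statement. They also show that $\bc_{r,D}\equiv0\bmod p^2$ if $D\geq2$ or $r=1$, and that $\bc_{r,1}\equiv0\bmod p$ if $r\leq p-2$. For $r\leq p-2$, the formulas now come from the terms $l=0,1$ of $\mathbf a_r$.

For $r\geq p-1$, use $\partial(0,u^{\rho-1})=(u^{p(\rho-1)},Hu^{\rho-1})$. If $r=p-1$, it gives $\bc_{r,1}\equiv(0,(y+1)u^{\rho-1})$. If $r=p$, use also $\partial(0,u^\rho)=(u^{p\rho},Hu^\rho)$, in which $u^{p\rho}$ projects to $0$ modulo $p^3$. We get $\mathbf a_p\equiv0$ and
\[
\bc_{p,1}\equiv\bigl(0,\ (y-1-p^{-1})u^{\rho-1}-yu^{\rho-2}\bigr)\bmod p.
\]
Applying $\nabla_1$ finishes the proof.
\end{proof}

\subsection{Solving the recursion}
By Lemma \ref{lem:residue},
\begin{equation}\label{eq:recv}
\bv(h)=\bg_r(h)+\sum_{D\geq1}\frac{W(h_D)}{h+h_D}\,\iota\bv(h_D).
\end{equation}
For a chain as in \eqref{eq:s}, write $h_i=(p+1)m_i+r_i$. Then $v(W(h_i))\geq(p-1)m_i+r_i-2$, and $v(h_{i-1}+h_i)\leq\log_p(m_{i-1}+1)+\log_p(m_i+1)$. Since $2\log_p(m_i+1)\leq m_i$,
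\begin{equation}\label{eq:chain}
v\Bigl(\prod_{i=1}^N\frac{W(h_i)}{h_{i-1}+h_i}\Bigr)\geq-\log_p(m_0+1)+\sum_{i=1}^N(3m_i+r_i-2).
\end{equation}
Two consecutive values of $r_i-2$ add up to $p-3\geq2$. So \eqref{eq:s} converges, $|s_\epsilon(h)|=O(h)$, and $s_0(h)\equiv1\bmod p^2$ if $m=0$. We also have
\begin{equation}\label{eq:recs}
\bigl(s_0(h),s_1(h)\bigr)=(1,0)+\sum_{D\geq1}\frac{W(h_D)}{h+h_D}\bigl(s_1(h_D),s_0(h_D)\bigr).
\end{equation}
The same estimate, without the first denominator, gives
\begin{equation}\label{eq:Ws}
v\bigl(W(h_D)s_0(h_D)\bigr)\geq3(D-1)+r'-2,\qquad v\bigl(W(h_D)s_1(h_D)\bigr)\geq3(D-1)+2.
\end{equation}

\begin{thm}\label{thm:tangent}
We have $v_0(\bv(h))=\min\{v(s_0(h)),v(s_1(h))\}$.
\end{thm}
\begin{proof}
We look for vectors $\be_r$ with coefficients in $\Q_p\langle y\rangle$ such that, with $\be_r^*(y)=\iota\be_{r'}(-y)$,
\begin{equation}\label{eq:e}
\be_r+\sum_{D\geq1}W(h_D)\bigl(s_1(h_D)\nabla_D\be_r+s_0(h_D)\nabla_D\be_r^*\bigr)=\bg_r.
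\end{equation}
Regard the sums as an operator on the pair $(\be_r,\be_{r'})$. By \eqref{eq:Ws}, its diagonal blocks have valuation at least $2$. Its off-diagonal blocks have valuations at least $r'-2$ and $r-2$, whose sum is positive. So \eqref{eq:e} has a unique solution, given by a geometric series.

Put $\bv'(h)=s_0(h)\be_r(h)+s_1(h)\be^*_r(h)$. Then
\[
\iota\bv'(h_D)=s_1(h_D)\be_r(-h_D)+s_0(h_D)\be_r^*(-h_D).
\]
So \eqref{eq:recs} and \eqref{eq:e} show that $\bv'$ satisfies \eqref{eq:recv}. The difference $\bv-\bv'$ has norm $O(h)$, by Lemma \ref{lem:g}, and satisfies the homogeneous recursion. Iterating this recursion and using \eqref{eq:chain} gives $\bv=\bv'$.

It remains to show that $\be_r(h)$ and $\be_r^*(h)$ are integral and independent modulo $p$. For $2\leq r\leq p-2$, \eqref{eq:Ws} gives $\be_r\equiv\bg_r\bmod p$. The same holds for $r=p-1$, because $\be_2$ is constant modulo $p$. Lemma \ref{lem:g} then gives independence for $2\leq r\leq p-1$.

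For $\{r,r'\}=\{1,p\}$, the geometric series first gives $v_0(\be_p)\geq-1$ and $\be_1\equiv\bg_1\bmod p^2$. With $\rho=p/(p+1)$, it follows that
\[
\be_p^*\equiv(0,-u^{\rho-1})\bmod p,\qquad\nabla_1\be_p^*\equiv-p\,(0,\ u^{\rho-1}+\tfrac12u^{\rho-2})\bmod p^2.
\]
Since $pW(1)s_0(1)\equiv1\bmod p$, equation \eqref{eq:e} gives $\be_p\equiv(0,\ 2u^{\rho-1}-\frac12u^{\rho-2})\bmod p$. So $\be_p$ and $\be_p^*$ are independent at every $y\in\Z_p$. Applying $\iota$ gives the case $r=1$.
\end{proof}

\subsection{Congruences}
\begin{proof}[Proof of Theorem \ref{thm:A}]
We first check that $\cg(a,a')$ may be computed on $G_\infty$ when $v(a),v(a')>\delta$. Over $\Q_{p^2}$, the adjoint of $\overline V_{k,0}$ is a sum of characters whose orders on inertia divide $p+1$. As $p\geq5$, none of them is cyclotomic. For any such character, restriction to the Kummer tower is injective on $H^1$ (\cite[Lemma 5.4.2]{GLS}). So $H^1(G_{\Q_p},\operatorname{ad}\overline V_{k,0})$ injects into $H^1(G_\infty,\operatorname{ad}\overline V_{k,0})$. At the first level where two lattices differ, they define a non-zero class in the former group, so they differ on $G_\infty$ at the same level. By \cite[Th\'eor\`eme 1]{Car}, so do their traces.

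For $g\in G_\infty$, write $\tr(g\mid\mathbf V)=\sum t_i(g)b^i$. By Proposition \ref{prop:uniform}, $v(t_i(g))\geq\delta-\tau_0$ for $i\geq1$. By Lemma \ref{lem:tangent} and Theorem \ref{thm:tangent}, $\min_gv(t_1(g))=\delta-\tau$. Hence $\tau\leq\tau_0$ and $\cg(a,a')\geq v(a-a')-\tau_0$.

If $\tau=-\infty$, all traces on $G_{\Q_p}$ would be constant to first order at $a=0$. But by Proposition \ref{prop:cover} they are the traces of a first order crystalline deformation of the irreducible representation $V_{k,0}$ along which $a$ varies. Such a deformation is non-trivial, so $\tau$ is finite.

If $v(b),v(b')>\tau_0-\tau$, then for $i\geq2$ we have $v(t_i(g)(b^i-b'^i))>\delta-\tau+v(b-b')$. So $\cg(a,a')=v(a-a')-\tau$.

For each rational $s>\delta$, the maximum principle gives an $a$ with $v(a)=s$ and $\cg(a,0)\leq s-\tau$. With Theorem \ref{thm:B}, this shows $\delta_p(k,n)\geq\max\{\delta,n+\tau\}$ for all $n$. The two statements on $\cg$ give the opposite inequality for $n\leq\delta-\tau_0$ and for $n\geq\delta+\tau_0-2\tau$, respectively.
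\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:A}]
In every weight we have $\tau\leq m$, with equality when $m=0$ by Theorem \ref{thm:B}. Apply this in the weights $h_D$. It shows that the $D$-th term of \eqref{eq:recs} has valuation at least $(p-1)D-r-v(m+D)$, with equality for $D=1$. By hypothesis, this number is positive for $D\geq2$. If it vanishes for $D=1$, then $r\neq1$. In that case $h_1<p$ and $s_0(h_1)$ is a unit, so $s_1(h)$ is a unit. In all cases, therefore,
\[
\min\{v(s_0(h)),v(s_1(h))\}=\min\{0,\ p-1-r-v(m+1)\}.
\]
This is the formula for $\tau$, and it shows $\tau\geq c$. In Lemma \ref{lem:compare}, the $j$-th term of $\tau_0$ is at most $c-\nu+v(j)+r-(p-1)D\leq\tau$. So $\tau_0=\tau$.
\end{proof}

\begin{rmk}\label{rmk:cancel}
Take $p=5$ and $k=2996$, so that $m=499$, $r=1$, and $\tau_0=c$. In \eqref{eq:recs} we have $W(5)/(h+5)=15/2$, $s_0(5)\equiv1\bmod 5$, and $s_1(5)\equiv6/5\bmod5$. The terms with $D\geq2$ vanish modulo $25$. So $s_0(h)\equiv1+9\equiv0\bmod5$ and $v(s_1(h))=1$. Thus $\tau=\tau_0-1$: near $a=0$, the congruences are one power of $p$ deeper than the sizes of the individual terms predict.
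\end{rmk}

\end{document}
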